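\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathsf d}
\newcommand{\D}{\mathsf D}
\newcommand{\kk}{\mathsf k}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\allowdisplaybreaks

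\begin{document}
\title{Existence and uniqueness for the non-cutoff Boltzmann equation in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Boltzmann equation without angular cutoff has a unique global solution near a Maxwellian in any bounded $C^{1,1}$ domain, for all $-3<\ga\le2$ and $0<s<1$. The boundary condition is either inflow or Maxwell reflection with an arbitrary measurable accommodation coefficient in $[0,1]$. Pure specular, bounce-back and diffuse reflection are included. The data need only be small in a polynomially weighted $L^\infty$ norm, and we obtain rates of convergence to equilibrium. Existence follows from barriers and a Liouville theorem. Uniqueness follows by interpolating between an $L^p$ energy estimate and an $L^1$ duality estimate in dyadic boundary layers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
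Near equilibrium, the cutoff Boltzmann equation in a bounded domain has been well understood since the work of Guo \cite{Guo}. The same is true of the non-cutoff equation without boundary \cite{AMUXY,GS}. The first global solutions near equilibrium that combine a general boundary with a non-cutoff kernel are due to Deng \cite{Deng}. That work treats $C^3$ domains, $\ga>-\frac32$, perturbations with Gaussian tails, and either inflow data or a constant accommodation coefficient in $(0,1)$. It does not prove uniqueness. Here we relax each of these hypotheses and prove uniqueness in the whole range of parameters.

\subsection{Model and bounded domain}
Write $\T=\pa_t+v\cdot\na_x$. We study
\begin{equation}\label{B}
\T F=Q(F,F),\qquad Q(F,G)=\int_{\R^3}\int_{\mathbb S^2}B\,(F'_*G'-F_*G)\,d\sigma dv_*,
\end{equation}
where $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$ and $B=|v-v_*|^\ga b(\cos\theta)$. The measurable function $b$ vanishes for $\theta>\frac\pi2$, and
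\[
\sin\theta\,b(\cos\theta)\approx\theta^{-1-2s}\ \text{ on }(0,\tfrac\pi2],\qquad -3<\ga\le2,\qquad 0<s<1 .
\]
The domain $\Om\subset\R^3$ is bounded, connected and $C^{1,1}$. Fix $\dd\in C^{1,1}(\R^3)$ with $\Om=\{\dd>0\}$, $|\dd|\le1$ and $|\na\dd|\le1$, equal to the signed distance near $\pa\Om$. Put $n=-\na\dd$ and $v_n=v\cdot n(x)$. The set $\Si=\pa\Om\times\R^3$ splits into $\Si_\pm=\{\pm v_n>0\}$ and $\Si_0=\{v_n=0\}$.

\subsection{Reformulation and boundary condition}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+g$. The problem becomes
\begin{equation}\label{P}
\T g=Q(F,g)+Q(g,\mu),\qquad g|_{t=0}=g_0,\qquad g=\cR g+g_{in}\ \text{ on }\Si_- .
\end{equation}
For the \emph{inflow} condition, $\cR=0$ and $g_{in}$ is given. For the \emph{Maxwell} condition, $g_{in}=0$ and
\[
\cR g=(1-\al)\,g\circ R_L+\al R_Dg,\qquad R_Dg=\sqrt{2\pi}\,\mu\int_{v_n>0}g\,v_n\,dv .
\]
Here $\al:\pa\Om\to[0,1]$ is measurable, and $R_Lv$ is either $v-2v_nn$ (specular) or $-v$ (bounce-back).

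The conserved quantities form a space $\cK$, which depends on the boundary condition.
\begin{itemize}
\item For inflow, $\cK=\{0\}$.
\item If $\al>0$ on a set of positive measure, $\cK$ consists of the constants.
\item If $\al=0$ a.e., $\cK$ is spanned by $1$, $|v|^2$ and, in the specular case, the functions $\mathbf b(x)\cdot v$ with $\mathbf b$ an infinitesimal rigid motion tangent to $\pa\Om$.
\end{itemize}

\subsection{Notations and function spaces}
Let $\<v\>=(1+|v|^2)^{1/2}$ and $|g|_q=\|\<v\>^qg\|_{L^\infty}$. A prime denotes evaluation at $v'$, and $\<\cdot,\cdot\>$ is the pairing in $v$. For functions of $v$ set
\[
(\D H)^2(v)=\int_{|z|\le2}\frac{|H(v+z)-H(v)|^2}{|z|^{3+2s}}dz,\qquad \|H\|_k^2=\int\<v\>^k\big(H^2+(\D H)^2\big)dv .
\]
On a bounded time interval, $\cW$ is the space of bounded functions $u(t,x,v)$ with $u\in L^2_{t,x}H^s(B_R)$ and $\T u\in L^2_{t,x}H^{-s}(B_R)$ for all $R$. Such functions have traces (Lemma \ref{trace}). A \emph{weak solution} of \eqref{P} is a function $g$, in $\cW$ on bounded time intervals, such that $F\ge0$, $|g|_q<\infty$, the equation holds in distributions, and the traces satisfy the initial and boundary conditions.

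\subsection{Main result: inflow boundary}
\begin{Thm}\label{T1}
There is $q_*=q_*(b,\ga,s)$ such that for every $q\ge q_*$ there are $\ve_*,\lambda_*,C_*>0$ with the following property. Let $0\le\lambda\le\lambda_*$, $\mu+g_0\ge0$, $\mu+g_{in}\ge0$ and
\[
\ve:=|g_0|_q+|e^{\lambda t}g_{in}|_q\le\ve_* .
\]
Then the inflow problem has a global weak solution with $|g(t)|_q\le C_*\ve e^{-\lambda t}$. On any time interval $[0,T]$, it is the only weak solution with $|g|_q\le C_*\ve_*$.
\end{Thm}

\subsection{Main result: Maxwell boundary}
\begin{Thm}\label{T2}
Let $\al:\pa\Om\to[0,1]$ be measurable and $q\ge q_*$. There are $\ve_*,\lambda_*,C_*>0$ with the following property. Let $\mu+g_0\ge0$, $\ve:=|g_0|_q\le\ve_*$, and
\begin{equation}\label{cons}
\int_{\Om\times\R^3}g_0\,\vp\,dxdv=0\qquad\text{for all }\vp\in\cK .
\end{equation}
Then the Maxwell problem has a global weak solution, and
\[
\<v\>^q|g(t,x,v)|\le C_*\ve\times
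\begin{cases}
e^{-\lambda_*t}&\text{if }\ga\ge0\text{ or }\operatorname{ess\,inf}\al>0,\\
(1+t\<v\>^\ga)^{-(q-q_*)/|\ga|}&\text{otherwise.}
\end{cases}
\]
On any time interval $[0,T]$, it is the only weak solution with $|g|_q\le C_*\ve_*$.
\end{Thm}

Neither theorem requires continuity of the data, a compatibility condition, or convexity of $\Om$.

\subsection{Main difficulties and idea of the proof}
\subsubsection{Existence}
We use no $L^2$ norm of the boundary values, so $\al$ may vanish. A barrier controls large velocities. For bounded velocities, the jumps of the collision operator reduce a pointwise bound to a bound in measure with respect to $v$, and this makes the grazing set negligible. If the global estimate failed, a limit of normalized solutions would be a nonzero bounded ancient solution of the linearized problem. A Liouville theorem excludes this.

\subsubsection{Uniqueness}
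The difference $h$ of two solutions is driven by $Q(h,g)$. In the layer where $\min(t,\dd)\approx\de$, the square of the $H^s_v$ norm of $g$ may be as large as $1/\de$. Each dyadic layer then contributes a term of the same size, and the sum diverges.

The gain comes from the direction of transport. Near the wall, $g$ can be this singular only at incoming velocities, and a solution of the adjoint problem only at outgoing ones. Their pairing therefore gains a power of $\de$ in $L^1$. Since $L^1$ does not control concentration near grazing velocities, we interpolate with an $L^p$ estimate for large $p$. That estimate uses the dissipation of $g$ itself, through a test function containing $g^2$.

\subsection{Related works}
Besides \cite{Deng}, the closest results concern the Landau equation. Carrapatoso and Mischler \cite{CM} obtained global existence for all accommodation coefficients, using the linear theory of \cite{BCMT}. Ouyang and Wu \cite{OW} proved uniqueness for inflow and diffuse reflection with compatible $C^5$ data. For the non-cutoff Boltzmann equation, a flat channel is treated in \cite{DLSS}, and conditional bounds in domains are proved in \cite{OS,IL}. Without boundary, $L^\infty$ solutions near equilibrium are constructed in \cite{AMSY,SS}. Uniqueness is proved in \cite{HST,DS} under H\"older or logarithmic regularity assumptions.

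Several of our tools are borrowed.
\begin{itemize}
\item Barriers for this equation, and the use of the nonlocal term in the maximum principle, come from \cite{Sil,SS}.
\item Weights and multipliers involving $v_n$ are used in \cite{CM}. The weight involving $x\cdot v/\<v\>$ comes from \cite{DD}.
\item Lemma \ref{convex} is a generalized relative entropy inequality \cite{MMP}.
\item The argument by contradiction is related to that of \cite{Guo}.
\item Section \ref{S5} combines the perturbation method of \cite{Caf}, doubling of variables, and the change of variables of \cite{IS2}.
\item Testing with the square of a bounded solution is a classical device for equations with quadratic growth.
\end{itemize}

\subsection{Discussions}
Uniqueness is proved within the class of small solutions. The constants $\lambda_*$ and $C_*$ come from a compactness argument and are not explicit. Our conclusions carry polynomial weights, and we do not study the propagation of the Gaussian weights used in \cite{Deng}.

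\subsection{Outline of the paper}
Section \ref{S2} collects the collision estimates and the barriers. Section \ref{S3} treats the linear problem. Section \ref{S4} proves existence and decay. Section \ref{S5} proves an interior H\"older estimate with exponent larger than $s$, and Section \ref{S6} proves uniqueness.

\section{Toolbox}\label{S2}
An exponent $q_0\ge20$ will be fixed in Lemma \ref{barrier}, and $q\ge q_0+1$. We call $F=\mu+a$ \emph{admissible} if $F\ge0$ and $|a|_q\le\ve_0$. The constant $\ve_0$ is decreased finitely many times.

\subsection{Collision operator}
Let $\tau=\tan\frac\theta2\in(0,1]$. For $y\in\R^3$, let $\omega$ range over the unit circle orthogonal to $y$, with normalized measure. Set
\[
z=\tau|y|\omega,\qquad z^*=\frac{z+\tau^2y}{1+\tau^2},\qquad d\nu=|y|^\ga\,\fb(\tau)\,d\tau\, d\omega\, dy,
\]
where $\fb\,d\tau=2\pi(1+\tau^2)^{\frac{3+\ga}2}b\sin\theta\,d\theta$, so that $\fb\approx\tau^{-1-2s}$. Taking $y=v_*'-v$ and $z=v'-v$ in the gain term gives the Carleman form \cite{ADVW,Sil}:
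\begin{gather*}
Q(a,\vp)=\cL_a\vp+c_a\vp,\qquad c_a=c_b\,a*|\cdot|^\ga,\qquad c_b=\int_0^1\fb\,\big[1-(1+\tau^2)^{-\frac{3+\ga}2}\big]d\tau,\\
\cL_a\vp(v)=\int a(v+y)[\vp(v+z)-\vp(v)]\,d\nu=\mathrm{p.v.}\!\int K_a(v,v')(\vp'-\vp)\,dv'.
\end{gather*}
The kernel $K_a(v,v+z)$ is even in $z$. For $a\ge0$,
\begin{equation}\label{K}
K_a(v,v+z)\approx|z|^{-3-2s}\int_{y\perp z,\ |y|\ge|z|}a(v+y)|y|^{\ga+2s+1}\,dy .
\end{equation}
The adjoint of $Q(a,\cdot)$ has the transposed kernel and is given by
\begin{equation}\label{adj}
\cL_a^*\vp(v)=\int a(v+y)[\vp(v+z^*)-\vp(v)](1+\tau^2)^{-\frac{3+\ga}2}d\nu .
\end{equation}
Define
\begin{gather*}
I(a,\vp)(v)=\int a(v+y)\vp(v+z)\1_{\<v+z\><\<v\>/10}\,d\nu,\\
[\vp]_v=\sup\big\{\<\xi\>^i|\na^i\vp(\xi)|:\ i\le2,\ \<\xi\>\ge\<v\>/10\big\}.
\end{gather*}

\begin{Lem}\label{point}
We have
\begin{equation}\label{Qpt}
|Q(a,\vp)|\le C[\vp]_v\int|a(v+y)|\big(|y|^\ga+\<v\>^{-2s}|y|^{\ga+2s}\big)dy+I(|a|,|\vp|).
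\end{equation}
There is $C_0=C_0(b,\ga,s)$ such that, for $a,\vp\ge0$ and admissible $F$,
\begin{equation}\label{I}
\begin{gathered}
I(a,\vp)\le C_0\<v\>^\ga\|\vp\|_{L^1}\sup_{|\xi|\ge|v|}\frac{\<\xi\>^8}{\<v\>^8}a(\xi),\\
\int\<v\>^2I(a,F)\,dv\le C_0\int\<v\>^{\ga+2}a\,dv .
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{Lstar}
|\cL_F^*\vp|\le C\<v\>^4[\vp]_v+C\|\vp\|_{C^2}.
\end{equation}
For the part of $\cL_F^*$ with $|v-v'|>1$, this holds without the derivatives of $\vp$.
\end{Lem}
\begin{proof}
For \eqref{Qpt}, use Taylor's formula and the symmetry in $\omega$ when $|z|\le\<v\>/2$. Bound the two terms separately when $|z|>\<v\>/2$.

In the integral $I$ we have $|v|>9$, $|v+z|\le|v|/10$ and $|y|\ge|z|\ge0.9|v|$. The component of $v+y$ along $z$ has length at least $0.8|v|$. The orthogonal component has length at least $|y|-0.1|v|$. Hence $|v+y|\ge\max(|v|,0.8|y|)$, and \eqref{K} gives the first bound in \eqref{I}. For the second, use $\<v\>^2\le2|z|^2$ and exchange pre- and post-collisional variables. This leaves $C\iint a(v_*)F(v)|v-v_*|^{\ga+2}$.

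In \eqref{adj}, $|z^*|\le\tau|y|$ and the mean of $z^*$ over $\omega$ is $O(\tau^2|y|)$. If $|v+y|\le|v|/10$, the segment $[v,v+z^*]$ lies outside $B_{|v|/2}$. If not, we use the decay of $F$. Taylor's formula then gives \eqref{Lstar}.
\end{proof}

\subsection{Bilinear forms and interior regularity}
We use two results of Imbert and Silvestre \cite[Theorems 4.1 and 1.5]{IS}. Let $K\ge0$ be a kernel and $\cL\vp=\mathrm{p.v.}\int K(\vp'-\vp)dv'$. Suppose that for $v$ in a ball and all $r>0$,
\begin{equation}\label{IS}
\begin{gathered}
\int_{|z|>r}\big[K(v,v+z)+K(v+z,v)\big]dz\le\Lambda r^{-2s},\\
\Big|\mathrm{p.v.}\!\int_{|z|<\min(r,1)}\big[K(v,v+z)-K(v+z,v)\big](1,z)\,dz\Big|\le\Lambda .
\end{gathered}
\end{equation}
The first result says that $|\<\cL H,\psi\>|\le C\Lambda\|H\|_{H^s}\|\psi\|_{H^s}$ for functions supported in a smaller ball.

For the second, suppose also that, for $H$ supported in the ball, $r\le1$ and unit vectors $e$,
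\[
c\|H\|_{H^s}^2\le-\<\cL H,H\>+\Lambda\|H\|_{L^2}^2,\qquad \int_{|z|<r}(z\cdot e)_+^2K(v,v+z)\,dz\ge cr^{2-2s}.
\]
Then bounded weak solutions of $\T u=\cL u+S$ with bounded $S$ are locally H\"older continuous, up to the final time. The H\"older norm is bounded by a multiple of $\|u\|_\infty+\|S\|_\infty$.

Put
\[
\phi(a)=\sup_v\,\<v\>^{-4}\int|a(v+y)|\,|y|^\ga\<y\>^2dy .
\]
A \emph{short kernel} is $\kk=K_a\1_{r\le|v-v'|\le1}$, or its transpose, with $\phi(a)\le1$ and $0\le r<1$. We write $\cL_\kk$ for the associated operator.

\begin{Lem}\label{forms}
Let $k\in\R$, let $\kk$ be a short kernel, and let $F$ be admissible. Then
\begin{gather}
|\<\cL_\kk H,\psi\>|\le C\|H\|_{k+8}\|\psi\|_{-k},\qquad \iint\<v\>^k|\kk|(H'-H)^2\le C\|H\|_{k+4}^2,\label{up}\\
\|H\|_k^2\le C\iint_{|v-v'|\le1}\<v\>^{k+3}K_F\,(H'-H)^2+C\int\<v\>^{k+3}H^2 .\label{low}
\end{gather}
The H\"older estimate above applies to $\cL_F$ and $\cL^*_F$, uniformly in $F$.
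\end{Lem}
\begin{proof}
We may assume $a\ge0$. We check \eqref{IS} with $\Lambda=C\<v\>^4\phi(a)$. The first line is immediate from the formulas for $\cL_a$ and $\cL_a^*$. For the first moment in the second line, $K_a$ is even, $|z^*|$ does not depend on $\omega$, and the mean of $z^*$ is $O(\tau^2|y|)$. For the zeroth moment, the two measures differ by a factor $1+O(\tau^2)$. The conditions $|z|<r$ and $|z^*|<r$ differ only for $\tau$ in an interval $[\tau_0,\tau_0+C\tau_0^3]$, on which $\fb$ has bounded integral.

A partition of unity into unit cubes now gives the first bound in \eqref{up}. The second follows from it and the identity $\int\kk(H'-H)^2dv'=\cL_\kk(H^2)-2H\cL_\kk H$.

Since $F\ge\mu/2$ on $B_3$, formula \eqref{K} gives
\begin{equation}\label{cone}
K_F(v,v+z)\ge c\<v\>^{\ga+2s+1}|z|^{-3-2s}\qquad\text{if }|v\cdot z|\le|z|\le1 .
\end{equation}
Let $r=|v-v'|\le c/\<v\>$ and $\rho=16\<v\>r$. The points $\xi$ with $\rho\le|\xi-v|\le2\rho$ and $|v\cdot(\xi-v)|\le\rho/8$ fill a set of measure at least $c\rho^3/\<v\>$. For these points, \eqref{cone} applies to both $(v,\xi)$ and $(v',\xi)$. Average the inequality
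\[
|H(v)-H(v')|^2\le2|H(v)-H(\xi)|^2+2|H(v')-H(\xi)|^2
\]
over $\xi$, and integrate against $\<v\>^kr^{-3-2s}$. This gives the first term in \eqref{low}, with weight $\<v\>^{k-\ga}$. The pairs with $r>c/\<v\>$ give the second term.

Finally, \eqref{low} and \eqref{cone} give the two remaining hypotheses of the H\"older estimate, for $K_F$ and for its transpose.
\end{proof}

\subsection{The weight function}
For $q_0\le k\le l\le q$ and small $\lambda\ge0$ we use three weights:
\begin{enumerate}
\item[(W1)] $w=e^{-\lambda t}\<v\>^{-l}$, if $\ga\ge0$;
\item[(W2)] $w=\<v\>^{-l}(1+\lambda t\<v\>^\ga)^{-(l-k)/|\ga|}$, if $\ga<0$;
\item[(W3)] $w=e^{-\lambda t}\<v\>^{-l}(1+\lambda_1x\cdot v/\<v\>)$, if $\ga<0$ and either $\cR=0$ or $\operatorname{ess\,inf}\al>0$.
\end{enumerate}
In (W3), $\lambda_1>0$ is so small that the last factor lies in $[\frac34,\frac54]$ and, in the Maxwell case, $(1-\al)w\circ R_L\le w$. Let $e(t)$ be the value of $w$ at $v=0$. For a large constant $A$ define the \emph{barrier}
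\[
m=w+A\,e(t)\,\zeta,\qquad \zeta=\mu\Big(1-\frac{v_n}{2\<v\>}\Big).
\]
Then $m\approx w$. We write
\[
S_m=\T m-Q(F,m),\qquad \cQ(m)=\sup_{|a|\le m}|Q(a,\mu)|,\qquad C_1=8C_0 .
\]
Note that $\cQ$ is subadditive.

\begin{Lem}\label{barrier}
If $q_0=q_0(b,\ga,s)$ is large, there are $\lambda_0,R,C>0$ such that for $\lambda\le\lambda_0$ and admissible $F$,
\begin{equation}\label{bar}
S_m\ge\big(8C_1\<v\>^\ga-C\1_{|v|\le R}\big)m,\qquad \cQ(m)\le\big(C_1\<v\>^\ga+C\1_{|v|\le R}\big)m .
\end{equation}
The first bound persists if $\fb$ is truncated to $\tau>1/j$ with $j$ large. On $\Si_-$ we have $\cR m\le m$. For (W1) and (W2) we have $\cR m\le(1-c\al)m$.
\end{Lem}
\begin{proof}
On $\Si_-$ we have $\zeta\circ R_L\le\mu\le\zeta$ and $R_D\zeta=(1-c_1)\mu$ with $c_1>0$. Also $R_Dw\le Ce(t)\mu$. Taking $A=(C+1)/c_1$ gives $\cR m\le m$. If $w$ is radial, it gives $m-\cR m\ge\al(w+e(t)\mu)$.

By Lemma \ref{point} it suffices to consider large $|v|$, where $m/w\to1$. The bound on $\cQ(m)$ follows from \eqref{Qpt} and \eqref{I}. Since $[w]_v\le Cw$, the same estimates give
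\[
|Q(F-\mu,m)|\le C\ve_0\<v\>^\ga m,\qquad |Q(\mu,w)|\le C\<v\>^\ga w,
\]
and show that $Q(\mu,\zeta)$ decays faster than any power. For (W3), the term $v\cdot\na_xw\ge c\lambda_1|v|w$ dominates all others.

For (W1) and (W2), $-\pa_tw\le C\lambda\<v\>^\ga w$, and $w\<v\>^{q_0}$ is nonincreasing in $|v|$. In $Q(\mu,w)$ put $\xi=v+y$. The region $|\xi|>|v|^{1/2}$ contributes $e(t)$ times a rapidly decaying function. In the other region, $|v+z|^2=|v|^2+|z|^2+2\xi\cdot z$ and $|z|^2\ge\tau^2\<v\>^2/2$. Expanding in $\xi\cdot z$, which has mean zero, we get
\[
\int w(v+z)\,d\omega\le w(v)\big[(1+\tau^2/2)^{-q_0/2}+C\tau^2|\xi|^2\<v\>^{-2}\big].
\]
Therefore
\[
Q(\mu,w)\le\Big(c_b-\int\fb\,\big[1-(1+\tau^2/2)^{-q_0/2}\big]d\tau+o(1)\Big)\<v\>^\ga w\qquad\text{as }|v|\to\infty .
\]
The integral tends to infinity with $q_0$, because $\int\fb=\infty$. Fix $q_0$ so that it exceeds $c_b+9C_1$. Then choose $R$ large and $\lambda_0,\ve_0$ small.
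\end{proof}

\begin{Lem}\label{gauss}
Let $F=\mu$ and $m_G=\mu^{2/3}+A\zeta$ with $A$ large. Then $\cR m_G\le m_G$, and $S_{m_G}\ge2\cQ(m_G)$ for large $|v|$.
\end{Lem}
\begin{proof}
The boundary inequality is proved as above. Write
\[
\mu_*^{2/3}(\mu_*')^{1/3}=\tfrac23\mu_*+\tfrac13\mu_*'-D .
\]
Then $D\ge0$, and $D\ge c$ when $|v_*|\le1$ and $|v_*'|\ge2$. For large $|v|$, conservation of energy gives
\[
\mu^{-2/3}Q(\mu,\mu^{2/3})=\tfrac13c_\mu(v)-\int BD\,d\sigma dv_*\le C\<v\>^\ga-c\<v\>^{\ga+2s}.
\]
It remains to show that $|Q(a,\vp)|\le Ce^{-c|v|^2}\mu^{2/3}$ for $|a|\le\mu^{2/3}$ and $\vp\in\{\mu,\zeta\}$. This is clear except for the gain term with $|z|>1$. There we use
\[
\mu^{2/3}(v+y)\,\mu(v+z)=\mu^{2/3}(v)\,\mu^{2/3}(v+y+z)\,\mu^{1/3}(v+z)
\]
together with $|v+y+z|+2|v+z|\ge|v|$, which follows from $|y|\ge|z|$.
\end{proof}

\section{Basic estimates and linear existence}\label{S3}
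In this section $F$ is admissible and we consider
\begin{equation}\label{lin}
\T u=Q(F,u)+S,\qquad u|_{t=0}=u_0,\qquad u=\cR u+u_{in}\ \text{ on }\Si_- .
\end{equation}

\subsection{The trace lemma}
The next lemma is standard; compare \cite{Mis,OS}.

\begin{Lem}\label{trace}
Every $u\in\cW$ is continuous in time with values in $L^2(\Om\times B_R)$, and has a bounded trace on $\Si$. For $\mathbf u=(u_1,\dots,u_N)\in\cW^N$, $\Xi\in C^2$ and $\chi\in C_c^\infty(\R^3_v)$,
\[
\Big[\iint\Xi(\mathbf u)\chi\,dxdv\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int_\Si v_n\,\Xi(\mathbf u)\chi=\sum_i\int_{t_1}^{t_2}\!\!\int_\Om\<\T u_i,\chi\,\pa_i\Xi(\mathbf u)\>.
\]
\end{Lem}
\begin{proof}
Localize in $x$ and $v$, and mollify in $x$ with kernels supported in a cone pointing into $\Om$. This commutes with $\T$, so $u^\eta\to u$ in $L^2H^s$ and $\T u^\eta\to\T u$ in $L^2H^{-s}$. The formula holds for the mollified functions. They are smooth in $x$ up to the boundary, and $\pa_tu^\eta\in L^2H^{-s}$.

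Apply the formula to $(u^\eta-u^{\eta'})^2v_n$ times a cutoff in time. This shows that the traces are Cauchy in $L^2_{loc}(v_n^2)$. Being bounded, they converge in $L^2_{loc}(|v_n|)$ up to the end times. Applying the formula to $(u^\eta-u^{\eta'})^2$ then gives convergence in $C_tL^2$. Now let $\eta\to0$.
\end{proof}

\subsection{Convexity and comparison}
\begin{Lem}\label{convex}
Let $u\in\cW$ solve the equation in \eqref{lin}, with $S\in L^2_{t,x}H^{-s}_{loc}$. Let $m>0$ be bounded, Lipschitz in $(t,x)$ and $C^2$ in $v$. Let $\Phi\in C^2$ be convex, $U=u/m$, and suppose that $f=m\Phi(U)$ is bounded. Then
\begin{equation}\label{GRE}
\T f\le Q(F,f)+\Phi'(U)S-\big(U\Phi'(U)-\Phi(U)\big)S_m-\int K_F\,m'D_\Phi\,dv',
\end{equation}
where $D_\Phi=\Phi(U')-\Phi(U)-\Phi'(U)(U'-U)\ge0$. It may be tested, in the sense of Lemma \ref{trace}, against nonnegative functions of $\cW$ with bounded support in $v$. The same holds with $\cL_F$ or $\cL_F^*$, and the corresponding kernel, in place of $Q(F,\cdot)$.
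\end{Lem}
\begin{proof}
For $u$ smooth in $v$, expanding the integrals gives the identity
\[
\Phi'(U)Q(F,u)+\big(\Phi(U)-U\Phi'(U)\big)Q(F,m)=Q(F,f)-\int K_Fm'D_\Phi\,dv'.
\]
The part $|v-v'|>1$ needs no smoothness. For the other part, mollify $u$ in $v$ and use \eqref{up} and Fatou's lemma. Then apply Lemma \ref{trace}.
\end{proof}

If $|f|\le C\<v\>^{-8}$, then by \eqref{Lstar} we may also test against functions $\Psi$ with bounded $[\Psi]_v$, such as $\Psi=1$.

On the boundary, suppose $0\le u_1\le\cR u_1$ and put $f=m^{1-p}u_1^p$. H\"older's inequality gives
\begin{equation}\label{jensen}
f\le(\cR m/m)^{p-1}\,\cR f\quad\text{on }\Si_-,\qquad\text{and we also have}\quad\int_{v_n<0}|v_n|\cR f\,dv\le\int_{v_n>0}v_nf\,dv .
\end{equation}
Finally, let $m\approx\<v\>^{-l}$ be a barrier, $|u|\le Cm$ and $|S|\le C\<v\>^2m$. Taking $\Phi=U^2$ and $\Psi=1$, and using \eqref{low}, we get
\begin{equation}\label{energy}
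\int_0^T\!\!\int_\Om\|u\|_{l-3}^2\,dxdt\le C_T .
\end{equation}

\begin{Lem}\label{comp}
(a) Let $u$ solve the equation in \eqref{lin}, and let $|u|\le Cm$ with $m\le C\<v\>^{-q_0}$ and $\cR m\le m$. Suppose $u\le m$ initially and $u-m\le\cR(u-m)$ on $\Si_-$. Suppose that on $\{u>m\}$,
\[
S-\vartheta S_m\le\int K_F\,(m'-u')_+\,dv'\qquad\text{for all }1\le\vartheta\le\sup u/m .
\]
Then $u\le m$.

(b) Let $u\in\cW$ solve $\T u=\cL u+S$ with $\cL\in\{\cL_F,\cL_F^*\}$, and let $\vp$ be smooth and bounded. Suppose $(u-\vp)_+$ has bounded support in $v$ and vanishes initially and on $\Si_-$. If $\T\vp-\cL\vp\ge S$ on $\{u>\vp\}$, then $u\le\vp$.
\end{Lem}
\begin{proof}
(a) Take $\Phi=(U-1)_+^3$. On $\{U>1\}$ we have $D_\Phi\ge\Phi'(U)(1-U')_+$, and $U\Phi'-\Phi=\vartheta\Phi'$ with $1\le\vartheta\le U$. Hence $\T f\le Q(F,f)$. Test with $1$ and use \eqref{jensen} with $u_1=(u-m)_+$. This gives $f=0$.

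(b) Apply Lemma \ref{convex} to $u-\vp$ with $m=1$. For $f=(u-\vp)_+^3$ it gives $\frac d{dt}\iint f\le\iint\cL f\le C\iint f$.
\end{proof}

\subsection{Linear existence}
\begin{Lem}\label{exist}
Let $m$ be a barrier and $T<\infty$.

(a) If $|u_0|,|u_{in}|\le Cm$ and $|S|\le C\<v\>^\ga m$, then \eqref{lin} has a unique solution $u\in\cW$ with $u/m$ bounded. When $u_0=u_{in}=0$, we write $u=\cG S$.

(b) Let $\Psi\ge0$ be Lipschitz, with bounded $[\Psi]_v$, and independent of $v$ on $\pa\Om$. Let $\Theta$ be bounded, and suppose $-\T\Psi-\cL_F^*\Psi\ge|\Theta|$, also when $\fb$ is truncated. Then there is $\psi\in\cW$ with
\[
-\T\psi=\cL_F^*\psi+\Theta,\qquad \psi|_{t=T}=0,\qquad |\psi|\le\Psi,\qquad \int(\cG S)\,\Theta=\int S\,\psi
\]
for all $S$ as in (a).

(c) Let $u_j$ solve \eqref{lin} with admissible $F_j\to F$ a.e., $|u_j|\le C\<v\>^{-q_0}$ and $|S_j|\le C\<v\>^{2-q_0}$. Then a subsequence converges locally uniformly in $(0,T]\times\Om\times\R^3$ to a function of $\cW$. The equation and the initial and boundary conditions pass to the limit.
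\end{Lem}
\begin{proof}
(a) Truncate $\fb$ to $\tau>1/j$, so that $Q(F,u)$ becomes $Q_j^+(F,u)-\nu_ju$. For nonnegative data, start from $u^0=0$ and solve along straight lines
\[
\T u^{i+1}+\nu_ju^{i+1}=Q^+_j(F,u^i)+S,\qquad u^{i+1}=\cR u^i+u_{in}\ \text{ on }\Si_- .
\]
The sequence increases. It stays below a multiple of $e^{Ct}m$, which is a supersolution by Lemma \ref{barrier}. Its limit solves the truncated problem. Signed data are handled by linearity.

Inequality \eqref{GRE} with $\Phi=U^2$ holds for the truncated problem and bounds its dissipation uniformly in $j$. By lower semicontinuity, a weak-$*$ limit as $j\to\infty$ has finite dissipation. Green's formula against smooth test functions is linear, so it passes to the limit. By Lemma \ref{forms} the limit lies in $\cW$, and Green's formula identifies its traces. Uniqueness follows from Lemma \ref{comp}(a) with arbitrarily small multiples of $e^{Ct}m$.

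(b) Repeat the construction backward in time, with the dual boundary operator and the supersolution $\Psi$. The dissipation is bounded by testing the inequality for $\psi^2$ against $\<v\>^{-10}$. The duality identity holds for the truncated problems by Green's formula. Each side is linear in one solution, so it passes to the limit.

(c) Use the H\"older estimate of Lemma \ref{forms}, the bound \eqref{energy}, and weak-$*$ compactness of the traces.
\end{proof}

\section{$L^\infty$ estimate and global existence}\label{S4}
Let $\ve$ be the size of the data in Theorem \ref{T1} or \ref{T2}. Let $m$ be the barrier with $k=q_0+1$ and $l=q$. We use (W3) whenever it is available, and (W1) or (W2) otherwise.

\subsection{Local nonlinear theory}
\begin{Lem}\label{local}
If $\ve$ is small, \eqref{P} has a weak solution on $[0,1]$ with $|g|_q\le C\ve$. Every weak solution with $|g|_q\le\ve_0$ satisfies $|g|\le C\ve e^{Ct}m$ and conserves $\iint g\vp$ for $\vp\in\cK$.
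\end{Lem}
\begin{proof}
By \eqref{bar}, the function $\bar m=e^{Ct}m$ satisfies $S_{\bar m}\ge2\cQ(\bar m)$ everywhere if $C$ is large. Choose $M_0=C\ve$ so that the data are bounded by $M_0\bar m$.

For $a$ in the convex set $\{\mu+a\ge0,\ |a|\le M_0\bar m\}$, let $g$ solve \eqref{lin} with $F=\mu+a$, $S=Q(a,\mu)$ and the given data. Lemma \ref{comp}(a) gives $|g|\le M_0\bar m$. Since $\T(\mu+g)=Q(\mu+a,\mu+g)$, it also gives $-(\mu+g)\le\eta\bar m$ for all $\eta>0$. By Lemma \ref{exist}, the map $a\mapsto g$ is continuous and compact in $L^1$. Schauder's theorem provides a fixed point.

For an arbitrary small solution put $M=\sup|g|/\bar m$. Comparison with $\max(M_0,M/2)\bar m$ gives $M\le M_0$. Finally, each $\vp\in\cK$ is a collision invariant with $\T\vp=0$ and zero boundary flux, so $\iint g\vp$ is conserved.
\end{proof}

\subsection{A Liouville theorem}
\begin{Prop}\label{liou}
Let $g$ solve $\T g=Q(\mu,g)+Q(g,\mu)$ for $t\le0$, with $g=\cR g$ on $\Si_-$. Suppose that $g\in\cW$ on bounded intervals, $|g|\le C\<v\>^{-q_0-1}$, and $\iint g(t)\vp=0$ for all $t$ and $\vp\in\cK$. Then $g=0$.
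\end{Prop}
\begin{proof}
{\bf Step 1. Gaussian tails.} Let $\tilde m$ be the barrier (W1) or (W2) with $k=q_0$, $l=q_0+1$ and $\lambda=\lambda_0$. It tends to zero pointwise as $t\to\infty$. On $[-T,0]$ put $\bar m=m_G+\tilde m(t+T)$. By Lemmas \ref{barrier} and \ref{gauss}, $S_{\bar m}\ge2\cQ(\bar m)$ for $|v|>R$.

Choose $M_0$, independent of $T$, so that $|g|\le M_0\bar m$ at $t=-T$ and for $|v|\le R$. With $M=\sup|g|/\bar m$, comparison with $\max(M_0,M/2)\bar m$ gives $M\le M_0$. Letting $T\to\infty$ we obtain $|g|\le C\mu^{2/3}$.

{\bf Step 2. Dissipation.} Apply Lemma \ref{convex} with $m=\mu$ and $\Phi=U^2$, and symmetrize the collision integrals. With $E(t)=\iint g^2/\mu$, we get
\[
\frac{dE}{dt}+\frac12\int B\mu\mu_*(U'+U'_*-U-U_*)^2\,d\sigma dv_*dvdx\le0 .
\]
Thus $E$ is bounded and nonincreasing, and the dissipation is integrable on $(-\infty,0)$. By Lemma \ref{exist}(c), a subsequence of $g(\cdot-j)$ converges to a solution $\mu U_\infty$ defined for all $t\in\R$. By Fatou's lemma its dissipation vanishes. Hence $U_\infty=a+\mathbf b\cdot v+c|v|^2$ with bounded coefficients depending on $(t,x)$, and $\T U_\infty=0$.

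{\bf Step 3. Classification.} Comparing powers of $v$ gives
\[
\na c=0,\qquad \pa_tc\,\mathrm{Id}+\na^{\rm sym}\mathbf b=0,\qquad \pa_t\mathbf b+\na a=0,\qquad \pa_ta=0 .
\]
Then $\pa_t^2\mathbf b=0$, so $\pa_t\mathbf b=0$ by boundedness. In the same way $\pa_tc=0$. So $a$ and $c$ are constants and $\mathbf b$ is a rigid motion.

For inflow, the boundary condition gives $U_\infty=0$. At a point where $\al>0$, the Maxwell condition gives $c=0$ and $|\mathbf b|=(1-\al)|\mathbf b|$. A nonzero rigid motion vanishes at most on a line, so $\mathbf b\equiv0$ unless $\al=0$ a.e. If $\al=0$ a.e., the condition reads $U_\infty\circ R_L=U_\infty$. In all cases $U_\infty\in\cK$, and orthogonality gives $U_\infty=0$.

By dominated convergence, $E(-j)\to0$ along the subsequence. Since $E$ is nonincreasing, $E\equiv0$.
\end{proof}

\subsection{Propagation of smallness to the boundary}
\begin{Lem}\label{prop}
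Let $u_j$ solve \eqref{lin} on intervals exhausting $(-\infty,0]$, with admissible coefficients. Suppose that, locally in time, $|u_j|\le C\<v\>^{-q_0}$, the sources are uniformly bounded, and the inflow terms tend to zero uniformly. If $u_j\to0$ locally uniformly in $(-\infty,0]\times\Om\times\R^3$, then $u_j\to0$ locally uniformly in $(-\infty,0]\times\big((\overline\Om\times\R^3)\setminus\Si_0\big)$.
\end{Lem}
\begin{proof}
Fix $t_0\le0$ and $(x_0,v_0)\in\Si$ with $\eta=|v_0\cdot n(x_0)|>0$. Let $0\le\Pi_0\le1$ be smooth on $\R^6$, zero near the origin, and equal to $1$ outside $B_{1/4}$. For small $\sigma>0$, $|t-t_0|\le\sigma$ and $t\le0$, put
\[
\vp=\sigma+\|u_j\|_\infty\,\Pi_0\Big(\frac{x-x_0-(t-t_0)v}{\eta\sigma},\frac{v-v_0}\eta\Big)+C_2(t-t_0+\sigma).
\]
The middle term is annihilated by $\T$, and its $C^2_v$ norm is bounded independently of $\sigma$. So $\vp$ is a supersolution in the tube $\{\Pi_0<1\}$, for some $C_2$ independent of $\sigma$ and $j$. Outside the tube, $|u_j|\le\vp$.

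Suppose $(x_0,v_0)\in\Si_+$. Then the tube does not meet $\Si_-$, and its section at time $t_0-\sigma$ lies in $\{\dd\ge\eta\sigma/4\}$. For large $j$, Lemma \ref{comp}(b) gives $|u_j|\le\vp$. Hence $|u_j|\le(1+2C_2)\sigma$ near $(t_0,x_0,v_0)$, and the same holds for the trace.

Thus the traces tend to zero locally uniformly on $\Si_+$. By the uniform decay in $v$ and the boundary condition, they do so on $\Si_-$ as well.

Suppose now $(x_0,v_0)\in\Si_-$. The initial section of the tube lies outside $\overline\Om$, and the tube meets $\Si$ in a compact subset of $\Si_-$. The same comparison applies.
\end{proof}

\subsection{Global nonlinear theory}
\begin{Prop}\label{apriori}
There are $\ve_1,\lambda_*,C_3>0$ with the following property. If $\lambda\le\lambda_*$, then every weak solution on $[0,T]$ with $|g|_q\le\ve_1$ and \eqref{cons} satisfies $|g|\le C_3\ve m$.
\end{Prop}
\begin{proof}
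Let $M=\sup|g|/m$, and suppose that the data are bounded by $\frac M2m$. We claim that there is $\de_0>0$, independent of $g$, $T$ and $\lambda$, such that
\begin{equation}\label{meas}
\big|\{v\in B_{R+1}:\ |g(t,x,v)|>\tfrac M4m\}\big|>\de_0\qquad\text{for some }(t,x)\in(0,T]\times\Om ,
\end{equation}
unless $M=0$. Suppose this fails, and apply Lemma \ref{comp}(a) to $\pm g$ with the barrier $\frac M2m$.

For $|v|>R$, the hypothesis of that lemma follows from \eqref{bar}. For $|v|\le R$, its left-hand side is at most $CMe(t)$. We may assume $F\ge\mu/2$ on $B_{R+3}$. Then \eqref{K} gives $K_F(v,v+z)\ge c|z|^{-3-2s}$ for all $|z|\le1$. So the right-hand side is at least $cMe(t)(\de_0^{-2s/3}-C)$. For small $\de_0$ we get $|g|\le\frac M2m$, which proves the claim.

If the proposition is false, there are solutions $g_j$ with $|g_j|_q\to0$ and parameters $\lambda_j\to0$ such that $M_j$ exceeds $j$ times the size of the data. Choose $(t_j,x_j)$ as in \eqref{meas}. By Lemma \ref{local}, $t_j\to\infty$. The functions
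\[
u_j(t)=\frac{g_j(t_j+t)}{M_j\,e_j(t_j)},\qquad -t_j\le t\le0,
\]
satisfy $|u_j|\le Ce^{C\lambda_j|t|}\<v\>^{-q_0-1}$ and $\T u_j=Q(F_j,u_j)+Q(u_j,\mu)$, with $F_j\to\mu$. Their inflow terms tend to zero.

By Lemma \ref{exist}(c), a subsequence converges to a function satisfying the hypotheses of Proposition \ref{liou}. The limit is therefore zero. By Lemma \ref{prop}, for every $\eta>0$, $u_j(0)\to0$ uniformly on $\overline\Om\times B_{R+1}$ outside the set $\{\dd<\eta,\ |v_n|<\eta\}$. For each $x$, this set has measure at most $C\eta$ in $v\in B_{R+1}$. This contradicts \eqref{meas}.
\end{proof}

\begin{proof}[Proof of existence and decay in Theorems \ref{T1} and \ref{T2}]
Suppose a solution with $|g|_q\le\ve_1$ exists on $[0,j]$. Proposition \ref{apriori} gives $|g(j)|_q\le C\ve$ with $C$ independent of $j$. If $\ve_*$ is small, Lemma \ref{local} extends the solution to $[0,j+1]$ with $|g|_q\le\ve_1$. So the solution is global and $|g|\le C_3\ve m$. Taking $\lambda=\lambda_*$ in the Maxwell case, we obtain the stated rates for $q_*\ge q_0+1$.
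\end{proof}

\section{Interior H\"older estimate}\label{S5}
Fix $\beta$ with $s<\beta<\min(1,2s)$. For $0<\ell\le1$, the cylinder of length $\ell$ at $(t_0,x_0,v_0)$ is
\[
\big\{t_0-\ell\le t\le t_0,\quad |x-x_0-(t-t_0)v_0|\le\ell^{1+\frac1{2s}},\quad |v-v_0|\le\ell^{\frac1{2s}}\big\}.
\]

\begin{Prop}\label{holder}
There is $N=N(s,\beta)$ such that the following holds for small $\ve_0$. Let $F$ be admissible and $\cL\in\{\cL_F,\cL_F^*\}$. Let $u\in\cW$ solve $\T u=\cL u+S$ in an open set containing this cylinder. Then for all $z$,
\[
|u(t_0,x_0,v_0+z)-u(t_0,x_0,v_0)|\le C\<v_0\>^N\big(|z|\,\ell^{-\frac1{2s}}\big)^\beta\big(\|u\|_\infty+\ell\|S\|_\infty\big).
\]
\end{Prop}
\begin{proof}
Normalize the last factor to be $1$.

{\bf Step 1. Rescaling.} Let $\mathsf M$ be the linear map that fixes $v_0^\perp$ and divides $v_0$ by $\<v_0\>$. For large $N_0$ and small $c_0$ put
\[
r_0=c_0\<v_0\>^{-N_0}\ell^{\frac1{2s}},\qquad \ell_0=r_0^{2s}\<v_0\>^{-\ga-2s}.
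\]
We regard $u$ as a function of $(t,x,v)$ through the point
\[
(t_0+\ell_0t,\ x_0+\ell_0tv_0+\ell_0r_0\mathsf Mx,\ v_0+r_0\mathsf Mv).
\]
Then $\T u=\tilde\cL u+\ell_0S$ on $\mathcal C_1$, where $\mathcal C_\rho=\{-\rho\le t\le0,\ |x|\le\rho,\ |v|\le\rho\}$ and $\tilde\cL$ is the rescaled operator. We compare $\tilde\cL$ with
\[
\cL_0\vp(v)=\ell_0\int\mu(v_0+y)\big[\vp(v+\mathsf M^{-1}z/r_0)-\vp(v)\big]d\nu .
\]
Since $z\cdot v_0=z\cdot(v_0+y)$, we have $|\mathsf M^{-1}z|\le|z|\<v_0+y\>$. Hence, for all $\rho>0$,
\begin{equation}\label{tail}
\ell_0\int\<v_0+y\>^{-20}\,\1_{|\mathsf M^{-1}z|>r_0\rho}\,d\nu\le C\rho^{-2s}.
\end{equation}

Let $\Lambda_0\ge0$ be the symbol of $-\cL_0$. The quadratic polynomial $v_*\mapsto|(v_*-v_0)\wedge\mathsf M^{-1}\xi|^2$ has both mean and supremum on $B_1$ comparable to $\<v_0\>^2|\xi|^2$. It is therefore of this size on a subset of $B_1$ of measure at least $c$, on which we may also require $|v_*-v_0|\approx\<v_0\>$. Integrating over this subset gives
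\begin{equation}\label{symb}
\Lambda_0(\xi)\ge c|\xi|^{2s}\qquad\text{for }|\xi|\ge1 .
\end{equation}

Let $0<r\le1$, and let $\vp(v)$ be bounded with $[\vp]_{C^\beta}\le1$ and $|\na^2\vp|\le r^{\beta-2}$. We claim that on $\mathcal C_1$,
\begin{equation}\label{cons2}
|\cL_0\vp|\le Cr^{\beta-2s},\qquad |(\tilde\cL-\cL_0)\vp|\le\ve'r^{\beta-2s},
\end{equation}
where $\ve'\to0$ as $\ve_0,c_0\to0$. Indeed, $F$ differs from the frozen coefficient $\mu(v_0+y)$ by at most $C(\ve_0+r_0)\<v_0+y\>^{-20}$. For $\cL=\cL_F$, the claim follows from \eqref{tail}, the symmetry of the jumps, and $\beta<2s$.

For $\cL=\cL_F^*$ there are two more errors. They come from $|z^*-z|\le\tau^2|y|$ and from the factor $1+O(\tau^2)$ in \eqref{adj}. Since $\beta>s$, we have $\int\fb\,\tau^{2\beta}d\tau<\infty$. So these errors are at most $C\<v_0\>^{3}r_0^{2s-\beta}$, which is small for large $N_0$ and small $c_0$.

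{\bf Step 2. Doubling of variables.} Let $0\le\Pi\le2$ be smooth, equal to $0$ on $\mathcal C_{1/4}$ and to $2$ outside $\mathcal C_{1/2}$, for $t\le0$. Set
\[
u^-=\max(u-\Pi,-1),\qquad u^+=\min(u+\Pi,1),
\]
extended by $-1$ and $1$ outside $\mathcal C_{1/2}$. Then $u^-\le u^+$. By Lemma \ref{forms}, both functions are uniformly continuous. We need no quantitative bound on their modulus of continuity.

Write $\mathbf z=(x,v)$ and $\varrho(\mathbf z)=|x|^{\frac\beta{1+2s}}+|v|^\beta$. For $\eta>0$, let $L<\infty$ be the least nonnegative constant such that
\[
u^-(t,\mathbf z)-u^+(t,\mathbf z')\le\eta+L\varrho(\mathbf z-\mathbf z')\qquad\text{for all }t\le0,\ \mathbf z,\ \mathbf z'.
\]
Let $\theta,\de\in(0,1)$ be chosen below. Fix $t,\mathbf z,\mathbf z'$ and define $r$ by $\varrho(\mathbf z-\mathbf z')=(\theta r)^\beta$. If $r\ge1$, the left-hand side is at most $2\theta^{-\beta}\varrho(\mathbf z-\mathbf z')$. Suppose $0<r<1$, and put $t_1=t-r^{2s}$. The function
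\[
\vp_1=\sup_{\mathbf y}\big[u^-(t_1,\mathbf y)-L\varrho(\cdot-\mathbf y)\big]-\tfrac\eta2
\]
is bounded and $L$-Lipschitz with respect to $\varrho$. It satisfies
\[
-1\le u^-(t_1)\le\vp_1+\tfrac\eta2,\qquad \vp_1-\tfrac\eta2\le u^+(t_1)\le1 .
\]
Mollify $\vp_1$ at scale $(\de r)^{1+2s}$ in $x$ and $\de r$ in $v$ to get $\vp_0$. Then $|\vp_0-\vp_1|\le CL(\de r)^\beta$. The solution of $\T\vp=\cL_0\vp$ with $\vp(t_1)=\vp_0$ is
\[
\vp(t_1+\sigma,x,v)=\int\vp_0(x-\sigma v+Y,v+V)\,P_\sigma(dY,dV).
\]
Here $P_\sigma$ is the probability measure with Fourier transform $\exp\big(-\int_0^\sigma\Lambda_0(\xi-\sigma'k)d\sigma'\big)$. On $[t_1,t]$ this formula gives
\[
[\vp]_{C^\beta_v}\le C_\de L,\qquad |\na_v^2\vp|\le C_\de Lr^{\beta-2}.
\]
Moreover,
\begin{equation}\label{smooth}
|\vp(t,\mathbf z)-\vp(t,\mathbf z')|\le CLr^\beta\theta,
\end{equation}
with $C$ independent of $\de$. To see this, rescale to $r=1$, which preserves \eqref{tail} and \eqref{symb}. Split the jumps of $\cL_0$ at length $1$. The symbol of the short jumps is at least $c|\xi|^{2s}-C$, and its derivatives are $O(\<\xi\>)$. So $P_1$ is the convolution of a probability measure with a Schwartz function whose seminorms are uniformly bounded. Hence $|\na_{x,v}\vp(t)|\le CL$, which gives \eqref{smooth}.

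By \eqref{cons2}, we may compare $u$ on $[t_1,t]$, using Lemma \ref{comp}(b), with the functions
\[
\vp\pm\Big(\Pi+\tfrac\eta2+CL(\de r)^\beta+(\,\cdot-t_1)\big(C+C_\de\ve'Lr^{\beta-2s}\big)\Big).
\]
They lie above $1$, respectively below $-1$, outside $\mathcal C_{1/2}$. Together with \eqref{smooth}, this gives
\[
u^-(t,\mathbf z)-u^+(t,\mathbf z')\le\eta+Lr^\beta\big(C\theta+C\de^\beta+C_\de\ve'\big)+Cr^{2s}.
\]
Choose $\theta$, then $\de$, then $\ve'$, so that the bracket is at most $\theta^\beta/2$. This is possible because $\beta<1$. We obtain $L\le L/2+C$, so $L\le2C$ for every $\eta$.

Letting $\eta\to0$ bounds the $C^\beta_v$ seminorm of $u$ on $\mathcal C_{1/4}$. Returning to the original variables proves the proposition, since large increments are controlled by $\|u\|_\infty$.
\end{proof}

We record two consequences. Taylor's formula gives
\[
\dd(x-\sigma v+\xi)\ge\dd(x)+\sigma v_n-C\sigma^2|v|^2-|\xi| .
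\]
As $1+\frac1{2s}>\frac32$, the cylinder at $(t,x,v)$ lies in $\{t>0\}\times\Om\times\R^3$ when
\[
\ell^{-1}=C\<v\>\big(t^{-1}+\dd^{-2/3}+(v_n)_-/\dd\big).
\]
Let $g$ be a weak solution with $|g|_q\le\ve\le\ve_0$. It satisfies $\T g=\cL_Fg+O(\ve\<v\>^{2-q})$. Interpolate between Proposition \ref{holder} and the bound $|g|_q\le\ve$, keeping the H\"older exponent above $s$. For any fixed $k$, and $q$ large enough, we get
\begin{equation}\label{Dg}
(\D g)^2\le C\ve^2\<v\>^{-k}\big(t^{-1}+\dd^{-2/3}+(v_n)_-/\dd\big).
\end{equation}
Next let $\psi$ be as in Lemma \ref{exist}(b), with $|\psi|\le C$ and $|\Theta|\le C/\de'$ for some $\de'\le1$. Extend $\psi$ and $\Theta$ by zero for $t>T$. Apply the proposition to $\psi(-t,-x,v)$ with $\ell\le\de'$. This gives
\begin{equation}\label{Dpsi}
(\D\psi)^2\le C\<v\>^{2N+1}\big(1/\de'+\dd^{-2/3}+(v_n)_+/\dd\big).
\end{equation}
The last terms in \eqref{Dg} and \eqref{Dpsi} are supported on opposite half-spaces.

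\section{Uniqueness}\label{S6}
Let $g$ and $\tilde g$ be weak solutions with the same data and $|g|_q,|\tilde g|_q\le\ve$. Then $h=\tilde g-g$ satisfies
\[
\T h=Q(\tilde F,h)+Q(h,F),\qquad h|_{t=0}=0,\qquad h=\cR h\ \text{ on }\Si_- .
\]
From now on $\cG$ refers to the coefficient $\tilde F$. Fix $p>5$ with $\ga>-3+5/p$. Let $m_0$ and $m_1$ be the barriers (W1) or (W2) with $\lambda=0$ and with $l=q_0$ and $l=q_0+1$ respectively. Put $k_0=q_0+4$ and $k_1=k_0+8$.

We take $q_*\ge10k_1$ so large that \eqref{Dg} holds with $k=k_1+2N+20$. We work on $(0,T)$ with $T\le T_0$, where $T_0$ is small and fixed. Constants do not depend on $\ve$, $T$, or the parameters $\de,\de'$ below.

\subsection{Layer norms}
For $0<\de\le T$ define
\begin{gather*}
P_\de=\{(t,x)\in(0,T)\times\Om:\ \de/2<\min(t,\dd)\le\de\},\qquad B(\de,T)^p=\frac1\de\int_{P_\de}\phi(h)^p\,dxdt,\\
\Theta_\de=\frac1T+\frac{\1_{t\le\de}}\de+\frac{\1_{\dd\le\de}}\de\frac{v_n^2}{\<v\>^6},\qquad \|u\|_{p,\de}^p=\int\Theta_\de\,m_1\Big|\frac u{m_1}\Big|^pdvdxdt,\\
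\Psi_\de=C_4\Big(2-\frac tT\Big)+\Big(1-\frac t\de\Big)_++\min\Big(\frac\dd\de,1\Big)\frac{v_n}{\<v\>^6}.
\end{gather*}
Recall that $\T\dd=-v_n$. By \eqref{Lstar}, if $C_4$ is large then
\[
1\le\Psi_\de\le C,\qquad -\T\Psi_\de-\cL^*_{\tilde F}\Psi_\de\ge\Theta_\de,
\]
also for truncated kernels. Moreover $\Psi_\de$ does not depend on $v$ on $\pa\Om$.

Let $u$ solve \eqref{lin} with coefficient $\tilde F$ and zero data, and let $m\approx\<v\>^{-l}$ be $m_0$ or $m_1$. For an exponent $p\ge2$ put
\[
U=u/m,\qquad H=|U|^{\frac p2-1}U,\qquad f=m|U|^p=mH^2 .
\]
For $\Phi=|U|^p$ we have $D_\Phi\ge c(H'-H)^2$. Test \eqref{GRE} with $\Psi_{\de'}$, and use Lemma \ref{barrier}, \eqref{low} and \eqref{jensen}. The term $C\int f$ is absorbed by $T^{-1}\int f$. We obtain
\begin{equation}\label{E}
\int\Theta_{\de'}f+\int_0^T\!\!\int_\Om\|H\|_{-l-3}^2+\int_0^T\!\!\int_{\Si_+}\al v_nf\le C\int_0^T\!\!\int_\Om\big|\<S,\Psi_{\de'}|U|^{p-2}U\>\big| .
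\end{equation}
In the inflow case we read $\al=0$ here.

Write $Q(h,F)=S^{\rm s}+Q^{\rm r}(h)$, where
\[
S^{\rm s}=\int_{|z|\le1}h(v+y)\,[g(v+z)-g(v)]\,d\nu .
\]
The remainder is linear in $h$ and satisfies
\begin{equation}\label{Qr}
|Q^{\rm r}(a)|\le I(|a|,F)+C\<v\>^{-q}\int|a(v+y)|\,|y|^\ga\<y\>^2dy .
\end{equation}
Put $h^{\rm r}=\cG Q^{\rm r}(h)$ and $h^{\rm s}=h-h^{\rm r}$.

\begin{Lem}\label{reg}
We have $B(\de,T)\le C\|h^{\rm s}\|_{p,\de}$.
\end{Lem}
\begin{proof}
For a function $a$ write $f_a=m_0|a/m_0|^p$. We first show that, with $U=h^{\rm r}/m_0$,
\begin{equation}\label{schur}
\int|Q^{\rm r}(a)|\,|U|^{p-1}dv\le\int(C_1\<v\>^\ga+C)(f_a+f_{h^{\rm r}})\,dv .
\end{equation}
For the first term of \eqref{Qr}, Young's inequality under the integral sign gives
\[
I(|a|,F)|U|^{p-1}\le\<v\>^2I\big(\<\cdot\>^{-2}f_a,F\big)+|U|^p\<v\>^{-\frac2{p-1}}I\big(\<\cdot\>^{\frac2{p-1}}m_0,F\big),
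\]
and we apply \eqref{I}. By H\"older's inequality, the second term of \eqref{Qr} is at most
\[
C\<v\>^{4-q}\Big(\int f_a(v+y)\,(|y|/\<y\>)^\ga\,dy\Big)^{1/p}.
\]
Its contribution is at most $C\int(f_a+f_{h^{\rm r}})$. This proves \eqref{schur}.

Apply \eqref{schur} with $a=h^{\rm r}$ and with $a=h^{\rm s}$. Test \eqref{GRE} for $h^{\rm r}$ with $1$. The damping $8(p-1)C_1\<v\>^\ga$ from \eqref{bar} exceeds the loss $3pC_1\<v\>^\ga$. Gronwall's lemma therefore gives
\[
\int(1+\<v\>^\ga)f_{h^{\rm r}}\le C\int\<v\>^2f_{h^{\rm s}}\le C\int m_1|h^{\rm s}/m_1|^p\le C\|h^{\rm s}\|_{p,\de}^p .
\]
By \eqref{E} and \eqref{schur}, $\int\Theta_\de f_{h^{\rm r}}$ obeys the same bound. Hence $\int\Theta_\de f_h\le C\|h^{\rm s}\|^p_{p,\de}$.

It remains to note that, by H\"older's inequality,
\[
\phi(h)^p\le C\int f_h\,dv,\qquad \phi(h)^p\le C\int f_h\,v_n^2\<v\>^{-6}dv\quad\text{if }|n(x)|=1 .
\]
The second bound needs $|y|^{\frac{\ga p}{p-1}}|y_1-c|^{-\frac2{p-1}}$ to be integrable on $B_1$, uniformly in $c$. This holds because $p>3$ and $\ga>-3+5/p$.
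\end{proof}

\subsection{$L^p$ estimate in a layer}
Let $E\subset P_\de$ be measurable. Let $\kk=\kk_{t,x}$ be a measurable family of short kernels with a fixed $r>0$. For bounded $\phi(t,x)$ put
\[
S=\1_E\,\phi\,\cL_\kk g,\qquad [\phi]_p=\Big(\frac1\de\int_E|\phi|^p\,dxdt\Big)^{1/p}.
\]
Then $|S|\le C_r\<v\>^{4-q}$, so $\cG S$ is defined. The estimates below are uniform in $r$.

\begin{Lem}\label{Lp}
For every $2\le p<\infty$ and $\de'\le T$ we have $\|\cG S\|_{p,\de'}\le C_p\,\ve\,[\phi]_p$.
\end{Lem}
\begin{proof}
Put $\hat g=g/\ve$ and absorb $\ve$ and $\1_E$ into $\phi$. Absorbing its sign into $\kk$, we assume $\phi\ge0$. Define $U,H,f$ as above with $u=\cG S$ and $m=m_1$. Let $\varpi=\<v\>^{2k_1}$ and, for fixed $(t,x)$,
\[
X=\|H\|_{-k_0},\qquad Y^2=\int\<v\>^{k_1}H^2(\D\hat g)^2dv,\qquad Z=\|\hat g\|_{k_1}.
\]
By \eqref{energy}, all three are square integrable in $(t,x)$. By \eqref{Dg}, $Z^2\le C/\de$ on $P_\de$.

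{\bf Step 1. Product estimates.} Let $\vartheta=\vartheta(H)$ be a $1$-Lipschitz function of $H$ vanishing at $0$. Since $|\hat g|\le\<v\>^{-q}$, the product rule for differences gives
\begin{equation}\label{prod}
\|\hat g\,\vartheta\|_{k_1}+\|\hat g^2\vartheta\|_{10k_1}\le C(X+Y).
\end{equation}
For any short kernel $\kk'$ and any functions $b_1,b_2$ we have the Leibniz formula
\[
\<\cL_{\kk'}b_1,b_2H\vartheta\>=\<\cL_{\kk'}(b_1H),b_2\vartheta\>-\<\cL_{\kk'}H,b_1b_2\vartheta\>-\iint\kk'\,b_2\vartheta\,(b_1'-b_1)(H'-H).
\]
We bound the first two terms by \eqref{up} and \eqref{prod}. For the third we use the Cauchy--Schwarz inequality, $|\vartheta|\le|H|$, the identity
\begin{equation}\label{swap}
H(b_1'-b_1)=\big[(b_1H)'-b_1H\big]-b_1'(H'-H),
\end{equation}
and again \eqref{up} and \eqref{prod}. This gives
\begin{equation}\label{leib}
|\<\cL_{\kk'}b_1,b_2H\vartheta\>|\le
\begin{cases}
CX(X+Y)&\text{for }(b_1,b_2)=(\hat g,\Psi_{\de'}),\ (\hat g^2,\varpi m),\ (\hat g^2\varpi,m),\\
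C(X+Y)^2&\text{for }(b_1,b_2)=(\hat g,\hat g^2\varpi).
\end{cases}
\end{equation}

{\bf Step 2. The source.} For $A\ge1$, split $|H|^{1-2/p}$ at the level $|H|=(A\phi)^{p/2}$. This yields
\[
\phi\,|U|^{p-2}U=\phi H|H|^{1-2/p}=A^{-1}H\vartheta_1(H)+2A^{\frac p2-1}\phi^{p/2}\vartheta_2(H),
\]
where $\vartheta_1$ and $\vartheta_2$ are $1$-Lipschitz and vanish at $0$. By \eqref{leib}, \eqref{up} and \eqref{prod}, for $b_2\in\{\Psi_{\de'},\hat g^2\varpi\}$,
\begin{equation}\label{src}
|\<S,b_2|U|^{p-2}U\>|\le CA^{-1}(X+Y)^2+C_A\phi^{p/2}Z(X+Y)\le\eta(X^2+Y^2)+C_\eta\phi^pZ^2 ,
\end{equation}
where $\eta>0$ is arbitrarily small. Let $\mathcal N$ denote the left-hand side of \eqref{E}, and let $J=\iint\phi^pZ^2\,dxdt$. Then
\begin{equation}\label{E1}
\mathcal N\le C\eta\iint(X^2+Y^2)+C_\eta J .
\end{equation}

{\bf Step 3. Control of $Y$.} By Lemma \ref{convex},
\[
\T\hat g^2\le\cL_F\hat g^2-\int K_F(\hat g'-\hat g)^2dv'+C\<v\>^{2-2q}.
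\]
Test this with $f\varpi$, test \eqref{GRE} for $f$ with $\hat g^2\varpi$, and add the results using Lemma \ref{trace}. To justify this, multiply $\varpi$ by a radial cutoff. The bounds below are uniform in the cutoff, which we then remove. Since $f(0)=0$, we get
\begin{multline*}
\int f\varpi K_F(\hat g'-\hat g)^2\le-\int_0^T\!\!\int_\Si v_nf\hat g^2\varpi+C\int f\\
+\int_0^T\!\!\int_\Om\Big(\<\cL_F\hat g^2,\varpi mH^2\>+\<\cL^*_{\tilde F}(\hat g^2\varpi),mH^2\>+p\<S,\hat g^2\varpi|U|^{p-2}U\>\Big).
\end{multline*}

Apply \eqref{low} to $\hat gH$, and use \eqref{swap} and \eqref{up}. This shows that the left-hand side is at least $\iint(cY^2-CX^2)$.

In the first two pairings on the right, the jumps longer than $1$ contribute at most $C\int f$ by Lemma \ref{point}. The shorter jumps contribute at most $CX(X+Y)$ by \eqref{leib}. The last pairing is bounded by \eqref{src}.

For inflow, $f=0$ on $\Si_-$, so the boundary term is nonpositive. For Maxwell reflection, on $\Si_-$ we have
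\[
f\le\cR f,\qquad \hat g^2\varpi\le(\hat g^2\varpi)\circ R_L+C\al,\qquad \hat g^2\varpi\le1 .
\]
Hence $f\hat g^2\varpi\le(f\hat g^2\varpi)\circ R_L+\al R_Df+C\al\cR f$. So the boundary term is at most $C\iint_{\Si_+}\al v_nf\le C\mathcal N$.

Altogether, $\iint Y^2\le C\mathcal N+CJ$. Insert this in \eqref{E1} and take $\eta$ small. We get $\mathcal N\le CJ\le C\de^{-1}\iint\phi^p$, which is the assertion.
\end{proof}

\subsection{The gain from duality}
\begin{Lem}\label{gain}
Suppose that $\de<\de'\le T$ and that $\max(t,\dd)>\sqrt{\de\de'}$ on $E$. Then
\[
\|\cG S\|_{p,\de'}\le C\ve\,(\de/\de')^\kappa\,[\phi]_p,
\]
where $\kappa=\kappa(p)>0$.
\end{Lem}
\begin{proof}
The map $\phi\mapsto\cG S/m_1$ is linear, and the measures $\de^{-1}\1_E\,dxdt$ and $\Theta_{\de'}m_1\,dvdxdt$ do not depend on the exponent. By the Riesz--Thorin theorem and Lemma \ref{Lp} with exponent $2p$, it suffices to prove the estimate for $p=1$ with $\kappa=\frac16$.

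Take $\psi$ from Lemma \ref{exist}(b), with $\Theta=\Theta_{\de'}\operatorname{sgn}(\cG S)$ and $\Psi=\Psi_{\de'}$. Then
\[
\|\cG S\|_{1,\de'}=\int_E\phi\,\<\cL_\kk g,\psi\>\,dxdt .
\]
Put $\Lambda=\sqrt{\de\de'}$ and $k=2N+6$. By \eqref{Dg} and \eqref{Dpsi}, on $E$ we have
\[
\|g\|_{k+8}^2\le C\ve^2/\de,\qquad \|\psi\|_{-k}^2\le C/\de .
\]
If $\dd>\Lambda$, then $\|\psi\|^2_{-k}\le C/\Lambda$. So \eqref{up} gives $|\<\cL_\kk g,\psi\>|\le C\ve(\de\Lambda)^{-1/2}$.

Otherwise $t>\Lambda$ and $\dd\approx\de$. Let $\rho=\de^{1/3}$. Choose smooth functions $\chi,\tilde\chi$ of $v_n/\rho$, with values in $[0,1]$, such that
\begin{itemize}
\item $\chi=1$ for $v_n\ge0$ and $\chi=0$ for $v_n\le-\rho$;
\item $\tilde\chi=1$ for $v_n\ge-2\rho$ and $\tilde\chi=0$ for $v_n\le-3\rho$.
\end{itemize}
We have $(\D\chi)^2+(\D\tilde\chi)^2\le C\rho^{-2s}\le C\de^{-2/3}$, and $\rho/\de=\de^{-2/3}$. So \eqref{Dg} and \eqref{Dpsi} give
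\[
\|(1-\chi)\psi\|_{-k}^2+\ve^{-2}\|\tilde\chi g\|_{k+8}^2\le C(\Lambda^{-1}+\de^{-2/3}).
\]
Write
\[
\<\cL_\kk g,\psi\>=\<\cL_\kk g,(1-\chi)\psi\>+\<\cL_\kk(\tilde\chi g),\chi\psi\>+\<\cL_\kk((1-\tilde\chi)g),\chi\psi\>.
\]
By \eqref{up}, the first two terms are at most $C\ve\de^{-1/2}(\Lambda^{-1}+\de^{-2/3})^{1/2}$. In the third term the supports are at distance at least $\rho$, so it is at most $C\ve\rho^{-2s}$.

In both cases $|\<\cL_\kk g,\psi\>|\le C\ve\,\de^{-1}(\de/\de')^{1/6}$, as required.
\end{proof}

\subsection{Proof of uniqueness in Theorems \ref{T1} and \ref{T2}}
We have $S^{\rm s}=\phi(h)\cL_\kk g$ for a short kernel $\kk$ with $r=0$. Let $S_j$ be obtained by taking $r=1/j$ and restricting to $\min(t,\dd)>2^{-j}T$.

By \eqref{up} and density, $S_j\to S^{\rm s}$ in the norm dual to $\|\cdot\|_{-k_0}$, for a.e.\ $(t,x)$. The difference is bounded in this norm by $C\|g\|_{k_1}$, which is square integrable by \eqref{energy}. So \eqref{E} with exponent $2$ shows that $\cG S_j\to h^{\rm s}$ in $L^2$. Bounds for $\cG S_j$ therefore pass to $h^{\rm s}$ by Fatou's lemma.

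Fix $\de'\le T$ and decompose $S_j$ into the layers $P_\de$ with $\de=2^{-i}T$, $i\ge0$. For $\de\ge\de'$ use Lemma \ref{Lp}. For $\de<\de'$ use Lemma \ref{gain} outside the corner $\{\max(t,\dd)\le\sqrt{\de\de'}\}$, and Lemma \ref{Lp} inside it. With Lemma \ref{reg} we obtain
\begin{equation}\label{iter}
B(\de',T)\le C\ve\Big(\sum_{\de\ge\de'}B(\de,T)+\sum_{\de<\de'}\Big(\frac\de{\de'}\Big)^\kappa B(\de,T)+\sum_{\de<\de'}B_c(\de,\de')\Big).
\end{equation}
Here $B_c$ is defined like $B$, with the integral restricted to the corner. The corner part of $P_\de$ has measure at most $C\de\sqrt{\de\de'}$, and $\phi(h)$ is bounded. Hence
\begin{equation}\label{corner}
B_c(\de,\de')\le\min\Big\{C(\de\de')^{\frac1{2p}},\ B\big(\de,\sqrt{\de\de'}\big)\Big\}.
\end{equation}

Fix $0<\eta<\min(\kappa,1/p)$ and put
\[
M(T)=\sup_{0<\de\le T}(\de/T)^\eta B(\de,T).
\]
This is finite because $B$ is bounded. The first two sums in \eqref{iter} are at most $C(T/\de')^\eta M(T)$. For small $\ve$ they can be absorbed, and we get
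\[
M(T)\le C\ve\sup_{\de'\le T}\sum_{\de<\de'}B_c(\de,\de').
\]
The first bound in \eqref{corner} now gives $M(T)\le CT^{1/p}$. Thus $M_*=\sup_{T\le T_0}T^{-1/p}M(T)$ is finite. The second bound in \eqref{corner} then gives
\[
\sum_{\de<\de'}B_c(\de,\de')\le M_*\sum_{\de<\de'}\Big(\frac{\de'}\de\Big)^{\eta/2}(\de\de')^{\frac1{2p}}\le CM_*T^{1/p}.
\]
Therefore $M_*\le C\ve M_*$, and $M_*=0$ if $\ve$ is small. So $\phi(h)=0$, that is, $h=0$ on $(0,T_0)$. The argument can be restarted at time $T_0$, and hence $h=0$ on the whole interval of existence.

Decreasing $\ve_*$ so that this argument applies with $\ve=C_*\ve_*$ completes the proof of Theorems \ref{T1} and \ref{T2}. \qed

\end{document}
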